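\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\eps}{\epsilon}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\ssa}{\mathsf{SSA}}
\newcommand{\mv}{\mathcal{V}}
\newcommand{\diam}{\operatorname{diam}}

\title{From Sparse to Light Spanners: Tight Bounds,\\ Linear Time, and Euclidean Lightness $O(\eps^{-d})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le and Solomon gave two black-box transformations from sparse spanners to light spanners. One runs in near-linear time but loses polynomial factors in $1/\eps$. The other is optimal up to polylogarithmic factors but is only known to run in polynomial time. We give a single transformation whose lightness is optimal up to a constant factor, for every stretch, and whose running time does not depend on $\eps$. Its applications include the following.
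\begin{itemize}
\item In \emph{Euclidean space} of fixed dimension $d\ge2$, every $n$-point set has a $(1+\eps)$-spanner of lightness $O(\eps^{-d})$ and degree $O(\eps^{1-d})$, computable in $O(\eps^{-d}n\log n)$ time. The lightness matches the known lower bound. The previous upper bound was $O(\eps^{-d}\log(1/\eps))$, even in the plane.
\item In \emph{graphs excluding a fixed minor}, a $(1+\eps)$-spanner of lightness $O(\eps^{-2})$ is computable in linear time. This also matches the known lower bound.
\item In \emph{general graphs}, a $(2k-1)(1+\eps)$-spanner of lightness $O_\eps(n^{1/k})$ is computable deterministically in $O(m)$ time, with no inverse-Ackermann factor.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{$t$-spanner} of a weighted graph $G=(V,E,w)$ is a spanning subgraph in which no distance exceeds $t$ times its value in $G$. Its cost is usually measured by its number of edges or by its \emph{lightness}, which is its weight divided by $w(\mst(G))$. Lightness is the harder measure to control, because one spanning tree has to pay for the edges of all weight scales together.

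Le and Solomon reduced the second measure to the first. Suppose that spanners with $\chi$ edges per vertex can be found for edges of nearly equal weight. The main theorem of~\cite{LS1} then gives, in near-linear time and with a factor $1+O(\eps)$ more stretch, lightness $O((\chi\eps^{-3}+\eps^{-4})\log(1/\eps))$. In~\cite{LS2} they obtained a dependence on $\eps$ that is optimal up to polylogarithmic factors, gave up the running time, and left open whether both can be had at once.

\begin{question}\label{q1}
What is the exact cost of passing from sparse to light spanners, and can it be attained in linear time?
\end{question}

\paragraph{Euclidean spanners}
For fixed $\eps$ and $d$, the greedy $(1+\eps)$-spanner in $\mathbb R^d$ has constant lightness~\cite{DHN93,DNS95}. Rao and Smith~\cite{RS98} bounded it by $\eps^{-O(d)}$ and asked for the exponent, and Narasimhan and Smid~\cite{NS07} proved $O(\eps^{-2d})$. Le and Solomon~\cite{LS19} proved $O(\eps^{-d}\log(1/\eps))$. They also showed that lightness $\Omega(\eps^{-d})$ and $\Omega(\eps^{1-d}n)$ edges are necessary when $\eps=\Omega(n^{-1/(d-1)})$. Recent papers still quote their upper bound as the best known~\cite{BKM26,BMS26}. The $O(n\log n)$-time construction of~\cite{LS1} in the algebraic computation tree (ACT) model has lightness $O(\eps^{-d-2}\log(1/\eps))$.

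\begin{question}\label{q2}
Does every finite subset of $\mathbb R^d$ have a $(1+\eps)$-spanner of lightness $O(\eps^{-d})$?
\end{question}

\paragraph{Minor-free graphs}
Borradaile, Le and Wulff-Nilsen~\cite{BLW17} proved that $K_r$-minor-free graphs have $(1+\eps)$-spanners of lightness $\tilde O(r/\eps^3)$. This was improved to $\tilde O(r/\eps+\eps^{-2})$ in~\cite{LS2}, along with a lower bound of $\Omega(r/\eps+\eps^{-2})$ for every fixed $r\ge6$. Here $\tilde O$ hides polylogarithmic factors in $r$ and $1/\eps$. For fixed $r$, the fast construction of~\cite{LS1} has lightness $O(\eps^{-4}\log(1/\eps))$.

\paragraph{General graphs}
For stretch $(2k-1)(1+\eps)$, Chechik and Wulff-Nilsen~\cite{CW16} obtained lightness $O_\eps(n^{1/k})$, and the best bound is now $O(n^{1/k}/\eps)$~\cite{LS2,Bod24}. For fixed $\eps$, the fastest construction with lightness $O(n^{1/k})$ takes $O(m\alpha(m,n))$ time~\cite{LS1}. The inverse-Ackermann factor was removed in~\cite{LS22} for sparse spanners, but not for light ones.

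\begin{question}\label{q3}
Can the optimal lightness for a fixed excluded minor, and lightness $O_\eps(n^{1/k})$ for general graphs, be achieved in linear time?
\end{question}

\subsection{Our Contribution}

The next three theorems answer Questions~\ref{q2} and~\ref{q3}. They hold for all $\eps\in(0,1/2)$, and all algorithms are deterministic.

\begin{theorem}\label{thm:euclid}
Fix $d\ge2$. Every set of $n$ points in $\mathbb R^d$ has a $(1+\eps)$-spanner of lightness $O(\eps^{-d})$ and maximum degree $O(\eps^{1-d})$. It can be computed in $O(\eps^{-d}n\log n)$ time in the ACT model.
\end{theorem}

The same lightness is obtained for unit ball graphs (Theorem~\ref{thm:ubg}).

\begin{theorem}\label{thm:minor}
In a $K_r$-minor-free graph with $m$ edges, a $(1+\eps)$-spanner of lightness
$O(r\sqrt{\log r}\,\eps^{-1}\log(1/\eps)+\eps^{-2}\log r)$
can be computed in $O(m)$ time. For fixed $r$ the lightness is $O(\eps^{-2})$.
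\end{theorem}

\begin{theorem}\label{thm:general}
In any weighted graph and for any $k\ge2$, a $(2k-1)(1+\eps)$-spanner of lightness $O(n^{1/k}\eps^{-2}\log(1/\eps))$ can be computed in $O(m)$ time.
\end{theorem}

The two $O(m)$ bounds are independent of $\eps$, $r$ and $k$. Two gaps in lightness remain. Theorem~\ref{thm:minor} is not known to be tight when $r$ grows. Theorem~\ref{thm:general} is a factor $\eps^{-1}\log(1/\eps)$ above the best polynomial-time bound.

\subsection{The Framework}

We use the interface of Le and Solomon, with a parameter $\psi\in[\eps,1]$ for the width of a weight class. They take $\psi=\eps$ in~\cite{LS1} and $\psi=1$ in~\cite{LS2}.

\begin{definition}
Let $H'\subseteq G$, let $L>0$, and let $\beta$ be a constant. A \emph{cluster graph} is a simple graph whose node set $\mv$ is a family of disjoint \emph{clusters} $C\subseteq V$, each with $\diam(H'[C])\le\beta\eps L$. Its edges are edges of $G$ that join different clusters and have weights in $[L,(1+\psi)L)$. In a \emph{weak} cluster graph we only require $d_{H'}(u,v)\le\beta\eps L$ for all $u,v$ in the same cluster.
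\end{definition}

A \emph{sparse spanner algorithm} ($\ssa$) with stretch $t\ge1$ and sparsity $\chi\ge1$ receives a cluster graph, with one representative vertex per cluster. It returns at most $\chi|\mv|$ of its edges. For every $H'$ as in the definition, adding the returned edges to $H'$ must give each edge of the cluster graph stretch at most $t(1+s\eps)$, where $s$ depends only on $\beta$. As in~\cite{LS1}, the $\ssa$ may assume that edges lighter than $L$ have stretch at most $t(1+\gamma\eps)$ in $H'$, for a constant $\gamma\le1/\eps$. It takes $O((m'+n')\tau(m',n'))$ time on $m'$ edges and $n'$ nodes, where $\tau\ge1$ is nondecreasing. Put
\[
\kappa=\chi/\psi,\qquad \sigma=\min\{1,\,t-1+\eps\},\qquad
\Lambda=\frac{\kappa}{\eps}\log\frac1\eps+\frac1{\sigma^2}\log\frac{2\kappa\sigma}{\eps}.
\]

\begin{theorem}[Main theorem]\label{thm:main}
Let $\eps$ be sufficiently small. Given an $\ssa$ for $G$ with $\beta=17$, one can construct a subgraph of $G$ with stretch $t(1+(s+O(1))\eps)$ and lightness $O(\Lambda)$. The running time is $O(m(\tau(m,n)+\alpha(m,n)))$. It is $O(m\tau(m,n))$ if the $\ssa$ accepts weak cluster graphs.
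\end{theorem}

\begin{theorem}[Tightness]\label{thm:lower}
Fix constants $\beta,C\ge1$ and let $\eps$ be sufficiently small. For all $t\ge1$, $\psi\in[\eps,1]$ and integers $\chi\ge1$, there is a graph in which every weak cluster graph has at most $3\chi|\mv|$ edges, and every $t(1+C\eps)$-spanner has lightness $\Omega(\Lambda)$.
\end{theorem}

In that graph, returning all edges is a valid $\ssa$. So no transformation can improve on $\Lambda$, logarithms included, whatever its running time. The table compares the bounds. Constant factors are omitted, and the last two rows are for $t=1$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
 & Width & Lightness & Time\\\hline
\cite{LS1} & $\psi=\eps$ & $(\chi\eps^{-3}+\eps^{-4})\log\frac1\eps$ & $m\eps^{-1}(\tau+\alpha+\eps^{-1})\log\frac1\eps$\\
Theorem~\ref{thm:main} & $\psi=\eps$ & $\chi\eps^{-2}\log\frac1\eps$ & $m(\tau+\alpha)$, or $m\tau$\\\hline
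\cite{LS2} & $\psi=1$ & $(\chi\eps^{-1}+\eps^{-2})\operatorname{polylog}\frac1\eps$ & polynomial\\
Theorem~\ref{thm:main} & $\psi=1$ & $\chi\eps^{-1}\log\frac1\eps+\eps^{-2}\log2\chi$ & $m(\tau+\alpha)$, or $m\tau$\\\hline
\end{tabular}
\end{center}

This answers Question~\ref{q1}, except for the factor $\alpha$ when the $\ssa$ needs connected clusters. None of our applications pays that factor.

\subsection{Overview of the Proofs}

Like~\cite{CW16,BLW17,LS1}, we charge spanner edges to the decrease of a potential that starts at $O(w(\mst))$. Our potential is the length of a tree, the \emph{skeleton}, that passes close to every vertex. One phase handles $\log(1/\eps)$ weight scales on one skeleton and then shortens it. Edges between distant parts of the skeleton let us cut long pieces out of it, and this pays for sending them to the $\ssa$.

The other edges are shortcuts along a path. We treat them as intervals on an Euler tour, a device that goes back to~\cite{CDNS92}, and select among them by a dyadic form of the local-ratio method for interval scheduling~\cite{BBF01}. The way we sum savings over dyadic intervals is borrowed from proofs of the analyst's traveling salesman theorem~\cite{Oki92}. This step is why the term $\eps^{-2}$ carries no factor $\log(1/\eps)$.

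By Theorem~\ref{thm:lower}, the Euclidean bound needs more than sparsity. We prune the input geometrically and bound the weight of certain exceptional edges directly. In the plane this is done by Jones's theorem~\cite{Jon90}, and for $d\ge3$ by a chain-counting argument. The remaining edges have small $\chi$ and are left to Theorem~\ref{thm:main}.

\section{Preliminaries}

Graphs are connected and have positive weights. It suffices to bound the stretch of edges. Logarithms are to base 2. We assume that $\eps$ is a sufficiently small power of 4 and that $\psi$ is a power of 2, since decreasing them by constant factors is harmless. A stretch factor $1+O(\eps)$ becomes $1+\eps$ by rescaling $\eps$. We write $B(x,r)$ for a closed ball. We use \emph{Vitali's lemma}: a finite family of balls, or of intervals, has a disjoint subfamily whose threefold dilations cover its union.

Linear time refers to a RAM with $\Theta(\log m)$-bit integers, in which weights support arithmetic and comparisons, and numbers of size $m^{O(1)}$ can be rounded to integers. Replacing each rounding and array access by a binary search, and computing spanning trees by Kruskal's algorithm, gives an ACT algorithm that is slower by a factor $O(\log m)$.

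\section{Applications of the Framework}

We use the following addendum to Theorem~\ref{thm:main}, which is proved along with it.
\begin{quote}
($*$) Let $E^*\subseteq E$, which need not be known to the algorithm. If each call to the $\ssa$ returns at most $\chi|\mv|$ edges \emph{outside} $E^*$, then the spanner has weight $w(E^*)+O(\Lambda)w(\mst)$.
\end{quote}
The \emph{trivial} $\ssa$ returns all edges. It has $t=1$ and $s=0$, and accepts weak cluster graphs.

\subsection{Euclidean Spaces and Unit Ball Graphs}

The \emph{unit ball graph} of $P\subset\mathbb R^d$ joins the pairs at distance at most 1. After scaling, the complete Euclidean graph is a special case.

\begin{theorem}\label{thm:ubg}
Fix $d\ge2$. Let $U$ be the unit ball graph of an $n$-point set $P\subset\mathbb R^d$, assumed connected, and let $G$ be a $(1+\eps)$-spanner of $U$ with $m$ edges. In $O(m\log n\log(1/\eps))$ ACT time one can compute a $(1+O(\eps))$-spanner $H$ of $U$ with lightness $O(\eps^{-d})$ and $\deg_H(p)\le\deg_G(p)$ for all $p$.
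\end{theorem}

If $\eps\le1/n$, then $U$ itself has lightness at most $n^2\le\eps^{-d}$ and degree less than $\eps^{1-d}$. So we assume $\eps>1/n$. Normalizing a grid on the surface of a cube gives a set $\Theta$ of $O(\eps^{1-d})$ unit vectors, at mutual angles $\Omega(\eps)$, such that every vector is within angle $\eps$ of one of them. We call that one its \emph{direction}.

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
By Theorem~\ref{thm:ubg}, it suffices to build a $(1+O(\eps))$-spanner of degree $O(\eps^{1-d})$ within the time bound. We use a variant of the gap-greedy algorithm~\cite{AS97}. In $O(n\log n+\eps^{-d}n)$ time, compute a well-separated pair decomposition~\cite{CK95}. It consists of $O(\eps^{-d}n)$ pairs $(A,B)$ that cover all pairs of points and satisfy $\diam A,\diam B\le\eps\operatorname{dist}(A,B)$. All its sets are intervals in one ordering of $P$.

Pick $a\in A$ and $b\in B$ in each pair, and scan the pairs by increasing $|ab|$. Let $\theta$ be the direction of $b-a$. If some $p\in A$ has no outgoing edge labelled $\theta$, and some $q\in B$ has no incoming edge labelled $\theta$, add $pq$ with that label. Search trees find $p$ and $q$ in $O(\log n)$ time, and degrees are at most $2|\Theta|$. For $u\in A$ and $v\in B$, there is an edge $pq$ with $|up|+|pq|+|qv|\le|uv|+O(\eps)|pq|$. It is either the edge just added or an earlier edge labelled $\theta$ that leaves $u$ or enters $v$. Induction on $|uv|$ gives stretch $1+O(\eps)$.
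\end{proof}

\paragraph{The construction}
Let $W=w(\mst(G))$. Let $\Gamma\subset\mathbb R^d$ be the union of the segments of $\mst(U)$; its length is at most $W$. Edges shorter than $W/m$ weigh at most $W$ in total, and they pass through Steps 1 and 2 unchanged. Orient every other edge $e$ from a \emph{tail} $p_e$ to a \emph{head} $q_e$. Label it with its direction $\theta$ and its \emph{scale}, the number $L_e=2^iW/m$ with $i$ an integer and $L_e\le|e|<2L_e$.

Once $\theta$ is fixed, the \emph{height} of a point $x$ is $z(x)=\langle x,\theta\rangle$, and \emph{horizontal} distances are measured after projection onto $\theta^\perp$. The \emph{boxes} of scale $L$ are the cells of a grid with height $L/100$ and horizontal diameter $\eps L$.

\medskip\noindent\textbf{Step 1.} Group the edges by direction, scale, box of the tail and box of the head. In each group, let $p^*$ be the highest tail, $q^*$ the lowest head, and $e_0$ any edge. Replace the group by the shorter of $p^*q^*$ and $e_0$, keeping the labels. (Extreme points of thin boxes are used similarly in~\cite{BMS26}.)

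No degree increases, and the new edges belong to $U$. A new edge of scale $L$ has length less than $2L$, rises by at least $0.9L$, and moves at most $4\eps L$ horizontally. Consequently:
\begin{itemize}
\item[(B1)] For each direction and scale, a box contains the tails of $O(1)$ edges.
\item[(B2)] Only $O(1)$ edges of scale $L$ go from one given set of diameter $O(\eps L)$ to another, since the two sets determine the direction up to $O(1)$ choices.
\end{itemize}

\noindent\textbf{Step 2.} Divide the scales into \emph{bands} $[L_j,L_j/\sqrt\eps)$, where $L_j=\eps^{-j/2}W/m$. For each direction and band, process the edges by increasing scale. The \emph{support} of an edge $e$ of scale $L$ consists of the surviving edges of smaller scale, with the same direction and band, whose endpoints lie within horizontal distance $25\eps L$ of $p_e$ and have heights in $[z(p_e),z(q_e)]$. Delete $e$ if the union of the height ranges of its support has length at least $L/100$. Call the resulting graph $G_2$.

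\medskip\noindent\textbf{Step 3.} Apply Theorem~\ref{thm:main} to $G_2$ with $\psi=1$ and the trivial $\ssa$. The parameter $\chi$ is $O(1)$ for $d=2$ and $O(\eps^{-3/2})$ for $d\ge3$.

\medskip
Box indices are $O(m/\eps)$ and are found by binary search. By (B1), an edge lies in $O(1)$ supports per scale, which are found by $O(1)$ box lookups. A band has $O(\log(1/\eps))$ scales, so the running time is as claimed.

\begin{lemma}
$G_2$ is a $(1+O(\eps))$-spanner of $U$.
\end{lemma}
\begin{proof}
Suppose Step 1 replaces $e$ by $f$, both of scale $L$. Then the polygonal path $p_ep_fq_fq_e$ has length $|e|+O(\eps L)$. If $f=p^*q^*$, this holds because the path is monotone in height. If $f=e_0$, then $|e_0|\le|p^*q^*|$ forces the endpoints of $e_0$ to be within $O(\eps L)$ of $p^*$ and $q^*$.

Suppose Step 2 deletes $e$. Apply Vitali's lemma to the tripled height ranges of its support. This gives edges of total height at least $L/900$, with height gaps of at least $L_j\ge\sqrt\eps L$ between consecutive ones. Go from $p_e$ through these edges to $q_e$. Each gap is crossed with a horizontal move of at most $50\eps L$, so its length exceeds its height by a factor $1+O(\eps)$. The same is true of each chosen edge. The first and last sides exceed their heights by $O(\eps L)$. So the path has length $(1+O(\eps))|e|$.

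Hence there are constants $C,c>0$ with the following property. Every edge $uv$ of $U$ has a polygonal path through points of $P$, of length at most $(1+C\eps)|uv|$, in which edges of $G_2$ contribute at least $c|uv|$. The other sides have total length at most $(1-c/2)|uv|$, so they are shorter edges of $U$. Induction on $|uv|$ gives stretch $1+2C\eps/c$.
\end{proof}

In particular $w(\mst(G_2))=O(W)$. It remains to choose the set $E^*$ in ($*$). It always includes the edges shorter than $W/m$.

\paragraph{The plane}
For a dyadic square $Q$ of side $\ell(Q)$, let $\omega(Q)$ be the width of the narrowest strip containing $\Gamma\cap3Q$. Here $3Q$ is the concentric square of three times the side. Jones's theorem~\cite{Jon90} states that, for any connected planar set $\Gamma$ of finite length,
\[
\sum_Q\omega(Q)^2/\ell(Q)=O(\operatorname{length}(\Gamma)).
\]
Use $W/m$ as the unit of the dyadic grid. Assign an edge of scale $L$ to the square $Q$ of side $2L$ that contains its tail. Both its endpoints lie in the strip, so it has one of $O(1+\omega(Q)/(\eps L))$ directions. For each such direction, $\Gamma\cap3Q$ has horizontal extent $O(\omega(Q)+\eps L)$, and so meets $O(1+\omega(Q)/(\eps L))$ boxes. By (B1), $Q$ receives $O(1+\omega(Q)^2/(\eps L)^2)$ edges.

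Put these edges in $E^*$ if $\omega(Q)>\eps L$. Jones's theorem gives $w(E^*)=O(\eps^{-2}W)$. Every other square receives $O(1)$ edges. So each cluster contains the tails of $O(1)$ edges of its cluster graph that are outside $E^*$. Now ($*$) applies with $\chi=O(1)$ and $\Lambda=O(\eps^{-2})$, which proves Theorem~\ref{thm:ubg} for $d=2$.

\paragraph{Higher dimensions}
Call an edge $e$ of $G_2$ \emph{dense} if $B(p_e,3L_e)$ contains $\eps^{-3/2}$ points of $P$ at mutual distances at least $\eps L_e$. Put the dense edges in $E^*$.

The edges of a cluster graph have $O(1)$ scales. Consider those of scale $L$ that are not dense and have their tails in one cluster, and let $e$ be one of them. All their heads lie in $P\cap B(p_e,3L)$, which is covered by fewer than $\eps^{-3/2}$ balls of radius $\eps L$. By (B2), there are $O(\eps^{-3/2})$ such edges. So ($*$) applies with $\Lambda=O(\eps^{-5/2}\log(1/\eps))=O(\eps^{-3})$. The next two lemmas give $w(E^*)=O(\eps^{-d}W)$, which completes the proof of Theorem~\ref{thm:ubg}.

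Put $\delta_j=\eps L_j$. Let $Y_j$ be a maximal $(\delta_j/4)$-separated set among the points of $\Gamma$ that lie within $\eps L_e$ of an endpoint of some dense edge $e$ of band $j$. We call its elements \emph{tokens}. The connected set $\Gamma$ has points at distances $0,\delta_j,\dots,\eps L_e-\delta_j$ from each such endpoint. Hence $B(p_e,\eps L_e)$ and $B(q_e,\eps L_e)$ each contain at least $L_e/L_j$ tokens.

\begin{lemma}
The dense edges of band $j$ have total length $O(\eps^{-d}\delta_j|Y_j|)$.
\end{lemma}
\begin{proof}
Fix a direction. By (B1), its dense edges in band $j$ can be colored with $O(1)$ colors so that any two edges of one color satisfy one of the following. Either their scales differ by a factor of at least $1000$, or they have the same scale $L$ and their tails differ by more than $20\eps L$ horizontally or more than $2L$ in height. It suffices to show that $\sum_eL_e/L_j\le|Y_j|$ for each color.

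Process the edges of one color by increasing scale. We maintain a partition of the tokens into directed paths, called \emph{chains}, starting from singletons. Each link $y\to y'$ of a chain is \emph{owned} by a processed edge $f$, such that
\begin{itemize}
\item[(i)] $|z(y)-z(p_f)|\le L_f/10$ and $|z(y')-z(q_f)|\le L_f/10$;
\item[(ii)] $y$ and $y'$ are within horizontal distance $10\eps L_f$ of $p_f$.
\end{itemize}
Thus a link rises by between $0.7L_f$ and $2.2L_f$, and it moves horizontally by at most $30\eps$ times its rise.

Let $e$ be the next edge, of scale $L$. We claim that a chain through a token of $B(p_e,\eps L)$ ends at height at most $z(p_e)+L/10$, and that a chain through a token of $B(q_e,\eps L)$ starts at height at least $z(q_e)-L/10$. Follow such a chain upward, respectively downward. Until it passes the stated height, it stays within horizontal distance $5\eps L+30\eps(L/10+\eps L)\le10\eps L$ of $p_e$. By (i), (ii) and the coloring, no link that we take from such a token is owned by an edge of scale $L$. So all these owners have scale at most $L/1000$.

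Suppose the upward walk passes the stated height. Its links that lie within heights $[z(p_e)+L/100,\,z(p_e)+L/10]$ then rise by at least $0.08L$ in total. By (i) and (ii), their owners belong to the support of $e$. By (i), the height range of an owner covers at least $5/7$ of that of its link. So Step 2 would have deleted $e$, a contradiction. The downward case is the same, with heights $[z(q_e)-L/10,\,z(q_e)-L/100]$. This proves the claim.

Distinct tokens of $B(p_e,\eps L)$ lie on distinct chains, because $2\eps L<0.7L_j$. The same holds at $q_e$, and the claim shows that the two sets of chains are disjoint. Join the ends of $L/L_j$ chains of the first set to the starts of $L/L_j$ chains of the second, by new links owned by $e$. These links satisfy (i) and (ii). The number of chains was initially $|Y_j|$, and it has dropped by $L/L_j$.
\end{proof}

\begin{lemma}
$\sum_j\delta_j|Y_j|=O(W)$.
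\end{lemma}
\begin{proof}
Let $\Psi(r)$ be the infimum of $\sum_C\diam C$ over finite covers of $\Gamma$ by sets $C$ of diameter at most $r$. It is nonincreasing and at most $W$. If $x\in\Gamma$ and $a\le\diam(\Gamma)/2$, the sets of any cover that meet $B(x,a)$ have total diameter at least $a$. Indeed, distance from $x$ is a 1-Lipschitz map of $\Gamma\cap B(x,a)$ onto $[0,a]$.

Fix $j$ and a cover by sets of diameter at most $\delta_j/10$. Let $R$ be the union of the balls $B(p_e,4L_e)$ over the dense edges of band $j$. Let $M$ be the total diameter of the sets that meet $R$. No set meets two of the balls $B(y,\delta_j/20)\subseteq R$ with $y\in Y_j$. Hence $M\ge\delta_j|Y_j|/20$.

By Vitali's lemma, choose disjoint balls $B(p_e,4L_e)$, $e\in E'$, whose triples cover $R$. In each, take balls of radius $\eps L_e/4$ around the $\eps^{-3/2}$ points that make $e$ dense. No set meets two of these small balls, so $M\ge\sum_{e\in E'}L_e/(4\sqrt\eps)$.

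Now replace the sets that meet $R$ by the balls $B(p_e,13L_e)$, $e\in E'$. These have total diameter at most $104\sqrt\eps M\le M/2$. Each has diameter at most $26\eps^{-3/2}\delta_j\le\delta_{j+4}/10$. Taking the infimum over covers gives
\[
\delta_j|Y_j|\le40\big(\Psi(\delta_j/10)-\Psi(\delta_{j+4}/10)\big),
\]
and the sum over $j$ telescopes.
\end{proof}

\subsection{General Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We use the $\ssa$ of~\cite{LS1}, with $\psi=\eps$. Halperin and Zwick~\cite{HZ96} compute, in linear time, a $(2k-1)$-spanner with $O(N^{1+1/k})$ edges of any unweighted $N$-vertex graph. Apply their algorithm to the cluster graph. Each edge is then replaced by at most $2k-1$ edges of weight less than $(1+\eps)L$, and at most $2k$ paths of weight at most $\beta\eps L$. This is valid for weak clusters. So Theorem~\ref{thm:main} applies with $t=2k-1$, $\chi=O(n^{1/k})$ and $\tau=O(1)$.
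\end{proof}

\subsection{Minor-free Graphs}\label{sec:minor}

A $K_r$-minor-free graph has $O(r\sqrt{\log r})$ edges per vertex~\cite{Kos82,Tho84}, and a cluster graph is a minor of $G$. So the trivial $\ssa$ has $\chi=O(r\sqrt{\log r})$ for $\psi=1$. Theorem~\ref{thm:main} gives the lightness in Theorem~\ref{thm:minor}. The factor $\alpha(m,n)$ is removed from the running time in Section~\ref{sec:time}.

\section{The Framework: Proof of Theorem~\ref{thm:main}}

We write $H$ for the spanner under construction. Edges are never removed from it. Changing $\sigma$ by a constant factor, we may assume that it is a power of 2 with $\eps\le\sigma\le1/2$ and $112\sigma\le t-1+112\eps$.

\subsection{Skeletons}

Put $c=13$.

\begin{definition}\label{def:skel}
A \emph{$\rho$-skeleton} is an unweighted tree $T$ with a map $\pi:V\to V(T)$, not necessarily onto, with the following property. Any $u,v\in V$ are joined in $H$ by a walk of weight at most $\rho(d_T(\pi u,\pi v)+c)$, which $\pi$ maps into the path of $T$ from $\pi u$ to $\pi v$. The \emph{potential} of the skeleton is $\rho|E(T)|$.
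\end{definition}

We call the vertices of $T$ \emph{nodes}. For an edge $e$ of $G$, put $\ell(e)=\lceil w(e)/\rho\rceil+c$. For $F\subseteq E$, let $T+F$ be obtained from $T$ by joining $\pi u$ and $\pi v$ with a new path of $\ell(e)$ edges, for each $e=uv\in F$.

\begin{observation}\label{obs:path}
Let $F\subseteq H$, and let $R$ be a simple path from $\pi u$ to $\pi v$ in $T+F$. Then $H$ has a $u$--$v$ walk of weight at most $\rho(|E(R)|+c)$, which $\pi$ maps into $R$.
\end{observation}
\begin{proof}
The path $R$ alternates between $k$ new paths and $k+1$ possibly trivial paths of $T$. Apply the definition to the latter. The new paths pay for all but one of the additive terms $c$.
\end{proof}

Consider a rooted tree, a subtree $S$ containing the root, and an integer $K\ge1$. Mark the root. Also mark each node of $S$ whose depth is a multiple of $K$ and which has a descendant in $S$ exactly $K-1$ levels below it. Grouping the nodes by their nearest marked ancestor partitions the tree into subtrees, which we call \emph{$K$-cells}. Three facts follow from the definition.
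\begin{itemize}
\item Every cell other than that of the root contains at least $K$ nodes of $S$.
\item Every node of $S$ is at distance less than $2K$ from the top of its cell.
\item The tops of adjacent cells are at distance exactly $K$.
\end{itemize}

\begin{lemma}[Coarsening]\label{lem:coarse}
Let $F\subseteq H$ and let $K\ge c$ be an integer. Let $S$ be a connected set of nodes of $T+F$, such that every node is within distance $3K$ of $S$. In time linear in the size of $T+F$, we can compute a tree $T'$ and a map $\phi:V(T)\to V(T')$ such that $(T',\phi\circ\pi)$ is a $K\rho$-skeleton of potential at most $\rho(|S|-1)$. It satisfies Definition~\ref{def:skel} even with $c-2$ in place of $c$.
\end{lemma}
\begin{proof}
Take a rooted spanning tree of $S$, and extend it to a spanning tree of $T+F$ by breadth-first search from $S$. Contract its $K$-cells to obtain $T'$ and $\phi$. The first fact gives $K|E(T')|\le|S|-1$. Every node is within $5K$ of the top of its cell. So the spanning tree path between nodes $a$ and $a'$ has at most $K(d_{T'}(\phi a,\phi a')+10)$ edges, and it maps onto the corresponding path of $T'$. Apply Observation~\ref{obs:path} and $c\le K$.
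\end{proof}

\subsection{The Algorithm}

We first find a spanning tree $T^0$ of weight $W\le2w(\mst)$ in linear time. Compute the largest weight $w^*$ of an $\mst$ edge by Camerini's linear-time algorithm~\cite{Cam78}. Give each edge of weight at most $w^*$ the integer weight $\lceil nw(e)/w^*\rceil$. Run the linear-time algorithm of Fredman and Willard~\cite{FW94} for minimum spanning trees with integer weights. The rounding costs at most $w^*$ in total.

Put $\mu=\lceil\chi\rceil\log(1/\eps)$ and $\rho_j=\eps^{-j}\mu W/m$. Initially $H$ consists of $T^0$ and all edges of weight at most $W$ that are lighter than $\rho_0/\eps$. Its weight is at most $W+\mu W/\eps=O(\Lambda W)$. Edges heavier than $W$ are spanned by $T^0$. If $\mu/\eps>m$ we are done, so assume $\mu/\eps\le m$.

Subdividing each edge $e$ of $T^0$ into $\lceil mw(e)/W\rceil$ edges gives a $(W/m)$-skeleton of potential at most $2W$. Apply Lemma~\ref{lem:coarse} to it, with $F=\emptyset$ and $S$ the whole tree, to get $\rho_j$-skeletons for $j=0,1,2$.

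There is a \emph{phase} for every $j\ge0$ with $\rho_j/\eps\le W$. It handles the set $E_j$ of edges with weights in $[\rho_j/\eps,\rho_j/\eps^2)$, and turns the $\rho_j$-skeleton into a $\rho_{j+3}$-skeleton. We show that for some $D\ge0$ the phase decreases the potential by at least $\rho_jD$ and adds weight $O(\Lambda\rho_jD)$ to $H$. The three sequences of skeletons start with total potential at most $6W$, so this gives lightness $O(\Lambda)$.

\subsection{Shortening the Skeleton}

Fix a phase with skeleton $(T,\pi)$. Write $\rho=\rho_j$, $N=|V(T)|$ and $K=\eps^{-3}$. Every $e\in E_j$ has $1/\eps\le\ell(e)\le K/2$.

Root $T$. Its \emph{core} is the subtree formed by the root and the nodes that have a descendant $K$ levels below them. Let $X$ be the number of nodes outside the core. The \emph{projection} of a node is its nearest ancestor in the core, which is at distance at most $K$. The projection of a vertex $u$ is that of $\pi u$.

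Partition the core into \emph{strands}: maximal downward paths in which each node but the last has exactly one child in the core. If the core has more than one node, each of its leaves has at least $K$ descendants outside it. In that case there are at most $2X/K$ strands.

Take an Euler tour of $T$ that visits children outside the core first, and number its positions consecutively. Each subpath of a strand, together with the nodes projecting to it, is traversed in one interval of the tour. For a whole strand, this interval is a walk from its top to its bottom. These walks have $N+X$ positions in total.

An edge of $E_j$ is \emph{near} if its endpoints project to nodes of one strand at distance at most $K$. Otherwise it is \emph{far}. The \emph{span} $[x_e,y_e]$ of a near edge $e=uv$ is the interval between the first visits to $\pi u$ and $\pi v$. Its \emph{saving} is $s(e)=y_e-x_e-\ell(e)$. A \emph{shortcut} is a near edge with $s(e)>\eps\ell(e)$. A \emph{packing} is a set of shortcuts whose spans have disjoint interiors. Let $Z$ be the largest total saving of a packing. An optimal packing is found in linear time by dynamic programming along the tour.

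Finally, consider the projections of endpoints of far edges that are more than $K$ from both ends of their strand. Among them, greedily choose a maximal set $z_1,\dots,z_k$ in which any two on the same strand are more than $2K$ apart. Put
\[
D=\max\{X,\ kK/6,\ Z-X\}.
\]
Then $X$, $kK$ and $Z$ are all $O(D)$.

\begin{lemma}\label{lem:shorten}
After adding edges of total weight $O(\rho D/\eps)$ to $H$, we can compute a $K\rho$-skeleton whose potential is smaller by at least $\rho D$. The time is $O(N+|E_j|)$.
\end{lemma}
\begin{proof}
It suffices to find $F$ and $S$ as in Lemma~\ref{lem:coarse}, with $|S|\le N-D$ and $\sum_{e\in F}\ell(e)=O(\min\{N,D/\eps\})$.

\emph{Case $D=X$.} Take $F=\emptyset$, and let $S$ be the core.

\emph{Case $D=Z-X$.} Let $F$ be an optimal packing. Then $\sum_F\ell(e)\le\min\{2N,Z/\eps\}$. In the walk of each strand, replace the spans of $F$ by their new paths. Let $S$ be the set of nodes on the resulting walks. Then $|S|\le N+X-Z$. The set $S$ is connected, since each walk still joins the two ends of its strand. Consecutive nodes of $T$ on a walk have projections at distance at most $K$. So every core node is within $2K$ of $S$, and every node is within $3K$.

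\emph{Case $D=kK/6$.} Let $B_a$ be the subpath of the strand with center $z_a$ and radius $K$. These subpaths are disjoint. For each $a$, choose a far edge $e_a$ with one endpoint projecting to $z_a$. The projection $z'_a$ of its other endpoint is not in $B_a$. Draw an arc from $a$ to $a'$ if $z'_a\in B_{a'}$. This digraph has no loops and has out-degrees at most 1. So it is 3-colorable, and we can find an independent set $A$ with $|A|\ge k/3$.

Add the edges $z_az'_a$, $a\in A$, to the core. For $a\in A$, regard each of the two halves of $B_a$ as a single edge; their interior nodes have degree 2. Deleting all $2|A|$ halves leaves a forest, because every $z_a$ then has degree 1. Extend this forest to a spanning tree. Exactly $|A|$ halves are left out.

Let $F=\{e_a:a\in A\}$. Form $S$ from the core by removing the interior nodes of the omitted halves and adding, for each $a\in A$, the path from $z_a$ to $z'_a$ through the new path of $e_a$. Then $S$ is connected, and every node is within $2K$ of it. Moreover
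\[
|S|\le N-|A|(K-1)+\sum_{a\in A}(\ell(e_a)-1)\le N-|A|K/2\le N-D,
\]
and $\sum_F\ell(e)\le kK/2$, which is $O(\min\{N,D\})$.
\end{proof}

\subsection{Spanning the Edges of a Phase}

\emph{Octave} $i$ consists of the edges of $E_j$ with weights in $[2^i\rho,2^{i+1}\rho)$. There are $\log(1/\eps)$ octaves. For octave $i$ we use the $\omega$-cells of $T$, with $S=V(T)$ and $\omega=\eps2^i$. The preimage of a cell under $\pi$ induces a subgraph of $H$ of diameter at most $\rho(4\omega+c)\le17\eps2^i\rho$. These preimages are our clusters.

An interval of the tour of length $\omega$ meets $O(1)$ cells. Indeed, after the tour enters a cell from above, it must descend $\omega$ levels or traverse a subtree with at least $\omega$ nodes before it changes cells again. The same holds in reverse when it leaves a cell upward. So among any three consecutive changes of cell, the first and last are at least $\omega$ steps apart.

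We now sort the edges of $E_j$ into four kinds. Some edges are \emph{deferred} to the $\ssa$, and for those we count the cells that contain their endpoints.

\paragraph{Near edges that are not shortcuts} Such an edge $uv$ has $d_H(u,v)\le\rho((1+\eps)\ell(uv)+c)=(1+O(\eps))w(uv)$ already.

\paragraph{Far edges} All far edges are deferred. If there is one, the core has more than one node. The projection of each endpoint is within $K$ of the end of a strand, or within $2K$ of some $z_a$. So the projections lie on $O(k+X/K)$ disjoint subpaths of strands, with $O(kK+X)$ nodes in total. The endpoints are therefore visited in $O(D/K)$ intervals of the tour, of total length $O(D)$. Since $\omega\le K$, they meet $O(D/\omega)$ cells.

\paragraph{Shortcuts with $y_e-x_e>2\ell(e)$} These are also deferred. Each saves more than half its span. By Vitali's lemma, the union of their spans has length at most $6Z$. In octave $i$ each span has length at least $2^i\ge\omega$. So again the endpoints meet $O(D/\omega)$ cells.

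\paragraph{Chords} We call the remaining shortcuts \emph{chords}. They satisfy $\ell(e)<y_e-x_e\le2\ell(e)$. The following lemma is proved in Section~\ref{sec:chords}.

\begin{lemma}\label{lem:chords}
Let $b=2^q\ge2$. In $O(|E_j|+N\log(1/\eps))$ time we can keep some chords and defer others, so that:
\begin{enumerate}
\item[(1)] The set $F$ of kept chords satisfies $\sum_{e\in F}\ell(e)=O(qZ/\sigma^2)$.
\item[(2)] If a chord $e=uv$ is neither kept nor deferred, then $d_{T+F}(\pi u,\pi v)\le(1+112\sigma)\ell(e)$.
\item[(3)] The ends of the spans of the deferred chords of octave $i$ are covered by $n'_i$ intervals of length $\eps2^i$, where $\sum_i2^in'_i=O(qZ/(b\sigma\eps))$.
\end{enumerate}
\end{lemma}

Let $b$ be the largest power of 2 that is at most $\min\{2\kappa\sigma/\eps,\,1/\sigma\}$, and add the kept chords to $H$. By Observation~\ref{obs:path} and the choice of $\sigma$, the chords in (2) have stretch $t(1+O(\eps))$.

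\paragraph{Calling the $\ssa$}
Split each octave into $1/\psi$ weight classes of equal width. In each class, discard the deferred edges that lie inside one cluster, and keep only the lightest deferred edge between each pair of clusters. Call the $\ssa$ on the resulting cluster graph, without its isolated nodes, and add the output to $H$.

We bound the stretch by induction on the classes in increasing order, taking $H'$ to be the final spanner. The induction hypothesis is the assumption that the $\ssa$ is allowed to make. An edge given to the $\ssa$ has stretch $t(1+s\eps)$. A discarded edge of a class with lower end $L$ pays at most $34\eps L$ more, to cross two clusters. So the induction closes with $\gamma=s+O(1)$.

Let $n_i$ be the number of cells met by the deferred edges of octave $i$. The calls add weight $O(\kappa\rho\sum_i2^in_i)$. With the edges of Lemmas~\ref{lem:shorten} and~\ref{lem:chords}, the phase adds weight
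\[
\rho D\cdot O\!\left(\frac\kappa\eps\log\frac1\eps+\frac{q}{\sigma^2}+\frac{\kappa q}{b\sigma\eps}\right).
\]
If $b=1/\sigma$, the third term is at most the first. Otherwise $b\ge\kappa\sigma/\eps$, and it is at most the second. Since $q\le\log(2\kappa\sigma/\eps)$, the total is $O(\Lambda\rho D)$, as required. Each edge takes part in at most one call, so ($*$) follows too.

\subsection{Running Time}\label{sec:time}

The edges are distributed into classes by one radix sort. Skeleton $j$ has $N_j\le1+2W/\rho_j=O(\eps^jm/\mu)$ nodes. Given the nodes $\pi u$ for all endpoints $u$ of $E_j$, phase $j$ takes $O(|E_j|+N_j\log(1/\eps))$ time outside the $\ssa$. This sums to $O(m)$. The inputs to the $\ssa$ have total size $O(m)$, so the calls take $O(m\tau(m,n))$ time. It remains to evaluate $\pi$.

\paragraph{Connected clusters}
Along each of the three sequences of skeletons, preimages of nodes only merge. Three union-find structures on $V$ therefore evaluate $\pi$ in total time $O(m\alpha(m,n))$~\cite{Tar75}.

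\paragraph{Weak clusters}
Here we drop from Definition~\ref{def:skel} the condition on where the walk is mapped. All the arguments above remain valid and yield weak cluster graphs.

Let $\xi(v)\in[0,2W]$ be the position of $v$ on a weighted Euler tour of $T^0$, and put $v$ in bucket $\lfloor\xi(v)/\rho_j\rfloor$. Choose one vertex in each nonempty bucket, and let $r_j(v)$ be the one chosen in the bucket of $v$. Then $d_H(v,r_j(v))\le\rho_j$. Whenever Lemma~\ref{lem:coarse} produces a $\rho_j$-skeleton, replace its map $\pi$ by $\pi\circ r_j$. This raises the additive constant from $c-2$ to $c$.

The map is now a table with $O(W/\rho_j)$ entries, and is evaluated in constant time. Buckets are nested, so table $j+3$ is computed from table $j$ and $\phi$ in time $O(W/\rho_j)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\paragraph{Minor-free graphs}
To finish the proof of Theorem~\ref{thm:minor}, we replace union-find by contraction, as in~\cite{Mar04,LS1}. Each sequence of skeletons keeps a list of the edges of its remaining phases, with their end nodes. After each coarsening we update the list, remove loops, and keep only the lightest of any parallel edges. The list then describes a minor of $G$, so it has at most $\chi N_j$ edges. Since $\mu\ge\chi$, these sizes sum to $O(m)$.

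Suppose an edge $e\in E_j$ is removed. Then in some skeleton of index at most $j$, it is either a loop or parallel to an edge that is no heavier and is processed in its own phase. So it suffers an additional error of at most $2c\rho_j=O(\eps)w(e)$. \qed

\section{Chords: Proof of Lemma~\ref{lem:chords}}\label{sec:chords}

View the tour as part of the real line. A packing of kept chords inside $[x,y]$ with total saving $\Sigma$ gives a route from $x$ to $y$ of length $y-x-\Sigma$. A shortest route between two positions of the tour corresponds to a walk in $T+F$.

\paragraph{Dyadic intervals}
Let $M=O(N)$ be a power of 2 that is at least eight times the length of the tour. For $2^i\le M$, points of the two grids $2^i\mathbb Z$ and $M/3+2^i\mathbb Z$ are at least $2^i/3$ apart. Given a chord $e$, choose $i$ with $4(y_e-x_e)\le2^i<8(y_e-x_e)$. Its span avoids one of the two grids, so it lies in an interval $I$ of that grid with $|I|=2^i$. Assign $e$ to $I$. Note that $\ell(e)\le|I|\le16\ell(e)$.

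Divide the intervals into $2q$ families, according to the grid and to $i\bmod q$. We treat each family separately, and from now on all intervals belong to one family. They are nested or have disjoint interiors, and distinct lengths differ by a factor of at least $b$.

\paragraph{Gains}
We process the intervals by increasing length and give each a \emph{gain} $g(I)\ge0$. We maintain the invariant that each processed interval $I$ contains a packing of kept chords with saving $\sum_{J\subseteq I}g(J)$. In particular, $\sum_Ig(I)\le Z$.

Consider $I$, and put $\eta=\sigma|I|$. Its \emph{portals} are the $1/\sigma+1$ points, including its ends, that divide it into parts of length $\eta$. For a portal $p$, let $g^-(p)$ be the total gain of the intervals $J\subsetneq I$ that end at or before $p$. Let $g^+(p)$ be the total gain of those that begin strictly before $p$. Then $h_I(p)=g^+(p)-g^-(p)$ is the total gain of those with $p$ in their interior.

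Let $p\le p'$ be portals. Applying the invariant to the maximal intervals $J\subsetneq I$ inside $[p,p']$ shows that
\begin{equation}\label{eq:avail}
[p,p']\text{ contains a packing of kept chords with saving at least }g^-(p')-g^+(p).
\end{equation}

Round the span of each chord $e$ assigned to $I$ outward to portals $p_e<p'_e$. Consider the maximum over these chords of
\[
s(e)-\big(g^+(p'_e)-g^-(p_e)\big).
\]
If it is at least $\eta$, call it $g(I)$ and keep a chord that attains it. Otherwise, or if $I$ has no chords, put $g(I)=0$. The subtracted term is the total gain of the intervals $J\subsetneq I$ that overlap $(p_e,p'_e)$. So the kept chord, together with the packings to the left of $p_e$ and to the right of $p'_e$, establishes the invariant for $I$.

Define the \emph{excess} of a chord by $\zeta(e)=s(e)-(g^-(p'_e)-g^+(p_e))$. By the choice of $g(I)$,
\begin{equation}\label{eq:excess}
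\zeta(e)\le g(I)+\eta+h_I(p_e)+h_I(p'_e).
\end{equation}

\paragraph{Selecting the chords}
A portal $p$ is \emph{bad} if $h_I(p)>\eta$, and \emph{good} otherwise. Defer the chords whose two portals are bad.

Group the chords with $p'_e$ good by their portal $p_e$. Scan each group by increasing $p'_e$, with a threshold that starts at $2\eta$. Keep $e$ if $\zeta(e)$ exceeds the threshold by at least $\eta$, and in that case raise the threshold to $\zeta(e)$. Treat the remaining chords, which have $p_e$ good, symmetrically: group them by $p'_e$ and scan by decreasing $p_e$. By~\eqref{eq:excess}, a group at portal $p$ keeps at most $(g(I)+h_I(p))/\eta$ chords.

\begin{claim}
If $e$ is scanned and not kept, then $[p_e,p'_e]$ contains a packing of kept chords with saving at least $s(e)-3\eta$.
\end{claim}
\begin{proof}
If $\zeta(e)<3\eta$, use~\eqref{eq:avail}. Otherwise an earlier chord $f$ of the same group was kept with $\zeta(f)>\zeta(e)-\eta$. Suppose $p_f=p_e$ and $p'_f\le p'_e$, with $p'_f$ good. Combine $f$ with the packing that~\eqref{eq:avail} gives for $[p'_f,p'_e]$. The saving is at least
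\[
s(f)+g^-(p'_e)-g^+(p'_f)=\zeta(f)+g^-(p'_e)-g^+(p_e)-h_I(p'_f)\ge s(e)-2\eta.
\]
In the other case, combine $f$ with the packing for $[p_e,p_f]$. The saving is at least $\zeta(f)+g^-(p'_e)-g^+(p_e)-h_I(p_f)$, and $p_f$ is good.
\end{proof}

So the route from $x_e$ through $p_e$ and $p'_e$ to $y_e$ has length at most $\ell(e)+7\eta\le(1+112\sigma)\ell(e)$. This proves (2).

\paragraph{Counting}
An interval $J\subsetneq I$ has at most $|J|/(\sigma|I|)$ portals of $I$ in its interior, since the two subdivisions are dyadic and aligned. Therefore
\begin{equation}\label{eq:sum}
\sum_I\sum_ph_I(p)\le\sum_Jg(J)\sum_{I\supsetneq J}\frac{|J|}{\sigma|I|}\le\frac{2Z}{b\sigma}.
\end{equation}
The number of chords kept in $I$ is at most $\big(g(I)+2\sum_p(g(I)+h_I(p))\big)/\eta$, and each has $\ell(e)\le\eta/\sigma$. By~\eqref{eq:sum}, one family keeps total length $O(Z/\sigma^2)$. Summing over the $2q$ families proves (1).

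Let $\operatorname{bad}(I)\le\sum_ph_I(p)/\eta$ be the number of bad portals of $I$. By~\eqref{eq:sum}, $\sum_I|I|\operatorname{bad}(I)\le2Z/(b\sigma^2)$ in each family. A deferred chord of octave $i$ is assigned to an interval with $|I|=\Theta(2^i)$, and both ends of its span are within $\sigma|I|$ of bad portals. The neighborhood of each bad portal is covered by $O(\sigma/\eps)$ intervals of length $\eps2^i$. Each $I$ serves $O(1)$ octaves, so (3) follows.

Finally, only $O(\log(1/\eps))$ interval lengths occur, and each is at least $1/\eps$. For each length there are $O(N)$ portals, and $g^\pm$ is computed by prefix sums in $O(N)$ time. The scan orders come from bucket sorting the chords by $x_e$ and by $y_e$. \qed

\section{Lower Bounds: Proof of Theorem~\ref{thm:lower}}

We give one graph for each term of $\Lambda$, and use the one for the larger term. Both consist of a path on $\{0,\dots,n\}$ with unit weights, together with heavier edges. Here $n$ is sufficiently large. The path is the minimum spanning tree. A cluster graph on the unit edges has singleton clusters and is a forest, so we need only consider the heavier edges.

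\paragraph{The first term}
Take the weights $L_a=\eps^{-1}(1+\psi)^a\le\eps^{-3/2}$, for $a=0,1,\dots$. There are $\Omega(\psi^{-1}\log(1/\eps))$ of them. The \emph{terminals} for $a$ are the multiples of $\lceil2\beta\eps L_a\rceil$.

For each $a$ in turn, repeat the following while possible. Find two terminals that each have fewer than $\chi$ edges of weight $L_a$ and are more than $2t\eps^{-3/2}$ hops apart, and join them by an edge of weight $L_a$. Degrees are bounded independently of $n$. So the number of terminals left with fewer than $\chi$ such edges is also bounded independently of $n$. Each $a$ therefore contributes weight $\Omega(\chi n/\eps)$.

Every cycle has more than $2t\eps^{-3/2}+1$ edges. Hence every $t(1+C\eps)$-spanner contains all the edges, and has lightness $\Omega(\kappa\eps^{-1}\log(1/\eps))$.

A cluster graph involves at most one weight $L_a$. Its clusters have diameter at most $\beta\eps L_a<1/\eps$, so distances inside them are measured along the path. Each cluster thus contains at most one terminal for $a$, and has degree at most $\chi$.

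\paragraph{The second term}
Put $\lambda=\kappa\sigma/\eps\ge1$. If $\sigma\ge\sqrt\eps$ or $\lambda\ge1/\sigma$, the second term of $\Lambda$ is at most a constant times the first. So assume $\sigma<\sqrt\eps$ and $\lambda<1/\sigma$. The stretch is at most $1+C'\sigma$, where $C'=2C+1$. Put
\[
\nu=\frac1{2\sqrt\lambda},\qquad\delta=\frac{2C'\sigma}{\nu\ln(1/\nu)}=O(\eps^{1/4}),\qquad f(x)=x^{1-\delta},\qquad A=2\max\{C',\beta\}.
\]
Take the lengths $\ell_0=\lceil1/\eps\rceil$ and $\ell_{a+1}=\lceil(1+6\nu)\ell_a\rceil\le(1+7\nu)\ell_a$, up to $e^{1/\delta}\ell_0$. There are $\Omega(1/(\nu\delta))=\Omega(\sigma^{-1}\log2\lambda)$ of them. They satisfy $f(\ell_a)=\Omega(\ell_a)$ and $f(\ell_{a+1})\ge(1+2\nu)f(\ell_a)$.

Let $\Pi_a$ be the power of 2 in $[A\sigma\ell_a,2A\sigma\ell_a)$, and let $g$ be the power of 2 in $[\sigma/\eps,2\sigma/\eps)$. For each $a$ and each $x\equiv a\Pi_a/g\pmod{\Pi_a}$ with $0\le x\le n-\ell_a$, join $x$ to $x+\ell_a$ by an edge of weight $f(\ell_a)$. Each $a$ contributes weight $\Omega(n/\sigma)$. So the graph has lightness $\Omega(\sigma^{-2}\log2\lambda)$.

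Every spanner contains all these edges. To see this, take one of length $\ell$, and consider the longest edge on any other path between its ends. Recall that $f$ is concave and $f(0)=0$.
\begin{itemize}
\item If that edge is longer than $\ell$, it weighs at least $(1+2\nu)f(\ell)$, and $2\nu>\sqrt\sigma>C'\sigma$.
\item If it has length $\ell$, it is shifted by at least $A\sigma\ell$. The path then weighs at least $f(\ell)+f(A\sigma\ell)\ge(1+A\sigma)f(\ell)$.
\item If it is shorter, all edges of the path have length at most $(1-\nu)\ell$. By concavity the path weighs at least
\[
f((1-\nu)\ell)+f(\nu\ell)\ge(1-\nu+\nu^{1-\delta})f(\ell)\ge(1+\nu\delta\ln(1/\nu))f(\ell)=(1+2C'\sigma)f(\ell).
\]
\end{itemize}

It remains to bound the size of a cluster graph. Its weights come from at most $\lceil\psi/(2\nu)\rceil\le\chi g$ consecutive indices $a$, and these use at most three values of $\Pi_a$. Since $d_G(x,y)\ge f(|x-y|)$, two vertices of one cluster satisfy $|x-y|\le\beta\eps\ell_a<\Pi_a/g$ for each such $a$. So for each of the three values, a cluster contains at most one multiple of $\Pi_a/g$. That vertex is a left endpoint only for indices $a$ in one residue class modulo $g$, and there are at most $\chi$ of those. Hence the cluster graph has at most $3\chi|\mv|$ edges. \qed

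\begin{thebibliography}{99}\small
\bibitem{AS97} S. Arya and M. Smid. Efficient construction of a bounded-degree spanner with low weight. \emph{Algorithmica}, 1997.
\bibitem{BBF01} A. Bar-Noy, R. Bar-Yehuda, A. Freund, J. Naor and B. Schieber. A unified approach to approximating resource allocation and scheduling. \emph{J. ACM}, 2001.
\bibitem{BKM26} S. Bhore, S. Kisfaludi-Bak, L. Milenkovi\'c, C. D. T\'oth, K. W\k{e}grzycki and S. Wong. Euclidean noncrossing Steiner spanners of nearly optimal sparsity. arXiv:2602.17801.
\bibitem{BMS26} K. Bhowmick, L. Milenkovi\'c and S. Solomon. Euclidean spanners with near-optimal average stretch. arXiv:2612.42195.
\bibitem{Bod24} G. Bodwin. An alternate proof of near-optimal light spanners. \emph{SOSA}, 2024.
\bibitem{BLW17} G. Borradaile, H. Le and C. Wulff-Nilsen. Minor-free graphs have light spanners. \emph{FOCS}, 2017.
\bibitem{CK95} P. B. Callahan and S. R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. \emph{J. ACM}, 1995.
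\bibitem{Cam78} P. M. Camerini. The min-max spanning tree problem and some extensions. \emph{Inform. Process. Lett.}, 1978.
\bibitem{CDNS92} B. Chandra, G. Das, G. Narasimhan and J. Soares. New sparseness results on graph spanners. \emph{SoCG}, 1992.
\bibitem{CW16} S. Chechik and C. Wulff-Nilsen. Near-optimal light spanners. \emph{SODA}, 2016.
\bibitem{DHN93} G. Das, P. Heffernan and G. Narasimhan. Optimally sparse spanners in 3-dimensional Euclidean space. \emph{SoCG}, 1993.
\bibitem{DNS95} G. Das, G. Narasimhan and J. Salowe. A new way to weigh malnourished Euclidean graphs. \emph{SODA}, 1995.
\bibitem{FW94} M. L. Fredman and D. E. Willard. Trans-dichotomous algorithms for minimum spanning trees and shortest paths. \emph{J. Comput. System Sci.}, 1994.
\bibitem{HZ96} S. Halperin and U. Zwick. Linear time deterministic algorithm for computing spanners for unweighted graphs. Manuscript, 1996. Stated also in~\cite{LS1,LS22}.
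\bibitem{Jon90} P. W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.}, 1990.
\bibitem{Kos82} A. V. Kostochka. The minimum Hadwiger number for graphs with a given mean degree of vertices. \emph{Metody Diskret. Analiz.}, 1982.
\bibitem{LS19} H. Le and S. Solomon. Truly optimal Euclidean spanners. \emph{FOCS}, 2019. arXiv:1904.12042.
\bibitem{LS1} H. Le and S. Solomon. A unified framework of light spanners I: Fast (yet optimal) constructions. arXiv:2106.15596.
\bibitem{LS2} H. Le and S. Solomon. A unified framework of light spanners II: Fine-grained optimality. arXiv:2111.13748.
\bibitem{LS22} H. Le and S. Solomon. Near-optimal spanners for general graphs in (nearly) linear time. \emph{SODA}, 2022. arXiv:2108.00102.
\bibitem{Mar04} M. Mare\v{s}. Two linear time algorithms for MST on minor closed graph classes. \emph{Arch. Math. (Brno)}, 2004.
\bibitem{NS07} G. Narasimhan and M. Smid. \emph{Geometric Spanner Networks}. Cambridge University Press, 2007.
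\bibitem{Oki92} K. Okikiolu. Characterization of subsets of rectifiable curves in $\mathbb R^n$. \emph{J. London Math. Soc.}, 1992.
\bibitem{RS98} S. B. Rao and W. D. Smith. Approximating geometrical graphs via ``spanners'' and ``banyans''. \emph{STOC}, 1998.
\bibitem{Tar75} R. E. Tarjan. Efficiency of a good but not linear set union algorithm. \emph{J. ACM}, 1975.
\bibitem{Tho84} A. Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 1984.
\end{thebibliography}

\end{document}
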